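\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title[Unique ergodicity and drift along curves]{Unique Ergodicity and Exponential Drift along Curves in Strata of Abelian Differentials}
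\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the analogue for interval exchanges of the problems of Mahler and Sprind\v{z}uk. On any absolutely continuous curve of length vectors, almost every point without connections is uniquely ergodic, provided the position and the velocity have nonzero symplectic pairing there. This removes the positivity hypothesis from a theorem of Minsky and Weiss. We also show that the corresponding Teichm\"uller geodesics equidistribute with respect to an affine measure.

Unique ergodicity comes from an induction on the topology of the part of a degenerating surface that is sheared by the curve. Equidistribution comes from the exponential drift, made quantitative by Margulis functions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $d\geq2$ and let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$. For $\lambda\in\R^d_+$, let $\cT_\lambda$ be the interval exchange with permutation $\pi$ and lengths $\lambda$. A \emph{connection} is a forward orbit segment from an interior endpoint of an image interval to an interior endpoint of an exchanged interval. There are none if the $\lambda_i$ are rationally independent \cite{Kea75}. The permutation defines the alternating form
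\[
Q(\lambda,\mu)=\sum_{i<j,\ \pi(i)>\pi(j)}(\lambda_i\mu_j-\lambda_j\mu_i).
\]

Masur \cite{Mas82} and Veech \cite{Vee82} proved that $\cT_\lambda$ is uniquely ergodic for almost every $\lambda$. Minsky and Weiss \cite{MW14} raised the problem of which lines and curves in $\R^d_+$ inherit this property. It is the counterpart of the problems of Mahler and Sprind\v{z}uk on Diophantine approximation on curves (see \cite{KM98}).

Extending the theorem of Kerckhoff, Masur and Smillie \cite{KMS86}, they proved inheritance for $C^2$ curves such that $(\lambda(s),\pm\lambda'(s))$ is a \emph{positive pair} for almost every $s$, and applied this to Mahler's curve $(s,s^2,\dots,s^d)$. Positivity requires $\lambda'(s)$ to pair under $Q$, with one sign, with \emph{every} invariant measure of $\cT_{\lambda(s)}$. It thus concerns the very measures that one wants to rule out. It has been checked by special arguments for some families, such as the billiards of \cite{Fra21}. We show that it suffices to test Lebesgue measure alone.

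\begin{thm}\label{main1}
Let $\lambda:I\to\R^d_+$ be an absolutely continuous curve. For almost every $s\in I$, at least one of the following holds:
\begin{enumerate}[\ \ \ (1)]
\item $\cT_{\lambda(s)}$ is uniquely ergodic;
\item $\cT_{\lambda(s)}$ has a connection;
\item $Q(\lambda(s),\lambda'(s))=0$.
\end{enumerate}
\end{thm}

Now let $\cH$ be a component of a stratum of translation surfaces of area one. The group $G=\SL_2(\R)$ acts on $\cH$, and we put
\[
a_t=\begin{bmatrix}e^t&0\\0&e^{-t}\end{bmatrix},\qquad u_r=\begin{bmatrix}1&r\\0&1\end{bmatrix}.
\]
The period coordinates of $z\in\cH$ are two classes $\Ree z,\Imm z\in H^1(M,\Sigma;\R)$, and $\langle\cdot,\cdot\rangle$ denotes the intersection pairing. Each affine invariant submanifold $\cN\subset\cH$ carries an affine probability measure $\nu_\cN$ \cite{EM18,EMM15}. We call $z$ \emph{generic} for $\nu_\cN$ if
\[
\frac1T\int_0^T\phi(a_tz)\,dt\longrightarrow\int\phi\,d\nu_\cN\qquad\text{for all }\phi\in C_c(\cH).
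\]
Chaika and Eskin \cite{CE15} proved that almost every point of a circle or horocycle is generic. Fr\k{a}czek, Shi and Ulcigrai \cite{FSU18} treated curves in the space of affine lattices and in related loci of torus covers. Our second theorem applies to curves in any stratum, which need not lie in a $G$-orbit.

\begin{thm}\label{main2}
Let $x:I\to\cH$ be an absolutely continuous curve and $\beta(s)=\Ree x(s)$. For almost every $s$ such that $x(s)$ has no vertical saddle connection and $\langle\beta(s),\beta'(s)\rangle\neq0$, there is an affine invariant submanifold $\cN\subset\cH$ with the following properties:
\begin{enumerate}[\ \ \ (1)]
\item $x(s)$ is generic for $\nu_\cN$;
\item $\dist(a_tx(s),a_ty)\to0$ as $t\to+\infty$, for some $y\in\cN$;
\item if the coordinates of $\beta(s)$ in an integral basis are linearly independent over $\overline{\mathbb Q}$, then $\cN=\cH$, so that $\nu_\cN$ is the Masur--Veech measure.
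\end{enumerate}
\end{thm}

For analytic families the hypotheses become explicit.

\begin{cor}\label{cor1}
Let $N\subset\R^d_+$ be a connected analytic submanifold on which the $1$-form $Q(\lambda,d\lambda)$ is not identically zero.
\begin{enumerate}[\ \ \ (1)]
\item If $N$ lies in no rational linear hyperplane, then $\cT_\lambda$ is uniquely ergodic for almost every $\lambda\in N$.
\item If $N$ lies in no linear hyperplane defined over $\overline{\mathbb Q}$, and the suspension of $\pi$ has no marked points, then the suspension of $\cT_\lambda$ is generic for the Masur--Veech measure for almost every $\lambda\in N$.
\end{enumerate}
\end{cor}

The condition on $Q$ holds for every line $\lambda+s\mu$ with $Q(\lambda,\mu)\neq0$, and for Mahler's curve. It also holds for every submanifold of the unit simplex of dimension at least $d-g$, where $2g$ is the rank of $Q$, since isotropic subspaces have dimension at most $d-g$. For four intervals it can be dropped, if we ask only for ergodicity.

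\begin{cor}\label{cor2}
Let $d=4$, and let $\lambda(s)$ be an analytic curve contained in no linear hyperplane. Then $\cT_{\lambda(s)}$ is ergodic for Lebesgue measure for almost every $s$.
\end{cor}

\begin{rem}
Neither (2) nor (3) can be removed from Theorem \ref{main1}. For $\pi=(4\,3\,2\,1)$ the second interval is fixed whenever $\lambda_1=\lambda_3+\lambda_4$, and this hyperplane contains lines with $Q\neq0$. If $\cT_\lambda$ has no connection and is not uniquely ergodic \cite{Kea77}, then the length vectors of its invariant measures fill a segment of such exchanges, along which $Q=0$. We do not settle whether unique ergodicity is inherited by nondegenerate curves with $Q(\lambda,\lambda')\equiv0$.
\end{rem}

Section \ref{sec:marg} is related to the quantitative form of the exponential drift of \cite{BQ11,EM18} developed by Tang \cite{Tan25}. There one follows the displacement between two nearby surfaces under $a_tu_r$, controls its growth by Forni's estimate \cite{For02}, and records the outcome in a Margulis function. The result is an alternative between transversal growth and exponential closeness to a special surface. In Lemma \ref{drift} we apply the expansion step of this scheme to the displacement from an invariant submanifold. No statement of \cite{Tan25} is used in the proofs.

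\subsection{Outline of Theorems \ref{main1} and \ref{main2}}
We may assume that $\Imm x(s)=\tau$ is constant. The displacement between two points of the curve is then
\[
\beta(s')-\beta(s)=\langle\beta(s),\beta(s')\rangle\,\tau+w,\qquad\langle\beta(s),w\rangle=\langle w,\tau\rangle=0 .
\]
Along a recurrent geodesic the first term outgrows the second, so the expanded curve drifts towards a horocycle. Margulis functions then show, for each $\cN$, that the geodesic either spends little time near $\cN$ or approaches it exponentially fast. This leads to Theorem \ref{main2}.

The main difficulty is to prove recurrence. On a divergent geodesic the curve need not resemble a horocycle. Think of two tori joined along a short slit. The curve shears them at different rates, possibly of opposite signs, and may not move the slit at all. So we cannot lengthen the slit by varying $s$, as in \cite{KMS86,MW02}. We wait for the flow to lengthen it.
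\begin{enumerate}[\ \ \ (i)]
\item Since $\langle\beta,\beta'\rangle\neq0$, some thick piece $Y$ of the surface is sheared at a nonzero rate.
\item Since there is no vertical saddle connection, $\partial Y$ eventually becomes long. The time at which this happens varies slowly with $s$.
\item For most $s$, no curve inside $Y$ is short at that time. Hence $Y$ has become part of a thick piece of larger complexity.
\end{enumerate}
The complexity is bounded, so eventually the whole surface is thick.

\subsection{Structure of the paper}
Section \ref{sec:prel} collects the results we quote and reduces the problem to curves of a special form. Section \ref{sec:pieces} describes the thick pieces. Section \ref{sec:rec} proves recurrence, Theorem \ref{main1} and Corollary \ref{cor2}. Section \ref{sec:marg} proves Theorem \ref{main2} and Corollary \ref{cor1}.

\section{Preliminaries}\label{sec:prel}
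\subsection{Translation surfaces}\label{sub:ts}
Fix a closed oriented surface $M$ and a nonempty finite set $\Sigma\subset M$, and put $S=M\setminus\Sigma$. Translation structures have area one and have their cone points in $\Sigma$. For Theorem \ref{main1} we allow points of $\Sigma$ of angle $2\pi$. The group $G$ acts on the pair of closed forms $(dx,dy)$ and leaves $M$ unchanged. Let $\sys(z)$ be the length of the shortest saddle connection. We call $z$ \emph{divergent} if $\sys(a_tz)\to0$ as $t\to+\infty$, and \emph{recurrent} otherwise. If $z$ has no vertical saddle connection, then its vertical flow is minimal \cite{Kea75}. If it is also recurrent, then this flow is uniquely ergodic \cite{Mas92}.

The \emph{suspension} of $\cT_\lambda$ is glued from the polygon with sides $(\lambda_i,\pi(i)-i)$ and rescaled to area one. Its vertical flow has $\cT_\lambda$ as a return map, and it has no vertical saddle connection if $\cT_\lambda$ has no connection. The sides identify $H^1(M,\Sigma;\R)$ with $\R^d$, and $\langle\cdot,\cdot\rangle$ with $\pm Q$. See \cite{Yoc10}.

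Homotopies and isotopies take place in $S$. A loop is \emph{essential} if it is not null-homotopic, so a loop around a puncture is essential. A connected subsurface $Y$ is \emph{essential} if its boundary curves are. An \emph{interior curve} of $Y$ is an essential simple closed curve in $Y$ that is not isotopic to a boundary curve. The \emph{complexity} $\xi(Y)$ is the largest number of disjoint, pairwise non-isotopic interior curves. Let $n_1$ be the largest number of disjoint, pairwise non-isotopic essential simple closed curves in $S$. An essential subsurface with $\chi(Y)<0$ cannot be isotoped off itself.

For a homotopy class $\gamma$, let $|\gamma|_z$, $h_z(\gamma)$ and $v_z(\gamma)$ be the infima of the length, of $\int|dx|$ and of $\int|dy|$. For multicurves we add over components. We use the following standard facts (see \cite{Raf07,DLR10}). The metric completion of the universal cover of $S$ is CAT(0). A simple essential class that does not surround a single puncture has a \emph{geodesic representative}, which is a concatenation of saddle connections. It realizes all three infima, on $gz$ for every $g\in G$. For a puncture loop we take the constant path. Pushing the saddle connections slightly apart and rounding the corners approximates the geodesic representative of a simple multicurve by embedded representatives, with lengths converging on every $gz$.

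\subsection{Dynamics of the Teichm\"uller flow}
For $w\in H^1(M,\Sigma;\mathbb C)$, the Avila--Gou\"ezel--Yoccoz norm $\|w\|_z$ is the supremum of $|w(\sigma)|/|\sigma|_z$ over the saddle connections $\sigma$ of $z$. Let $\dist$ be the associated metric. We need the following properties \cite[\S5]{AG13}.
\begin{itemize}
\item An element $g\in G$ distorts the norm and the metric by a factor at most $\|g\|^2$.
\item For real $w$, the function $e^{-t}\|w\|_{a_tz}$ is nonincreasing in $t$, and $e^{t}\|w\|_{a_tz}$ is nondecreasing.
\item If $w$ is real or purely imaginary, is tangent to $\cH$, and $\|w\|_z\leq1/4$, then the segment from $z$ to $z+w$ exists and has length at most $2\|w\|_z$.
\item The function $\log\sys$ is $1$-Lipschitz.
\end{itemize}

\begin{thm}[\cite{For02}, {\cite[Proposition 4.3]{AG13}}]\label{forni}
For each compact $K\subset\cH$ there is $T_K$ with the following property. Suppose that $z,a_tz\in K$ and that the orbit segment between them spends time at least $T_K$ in $K$. Then for real $w$,
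\[
e^{-t}\|w\|_{a_tz}\leq\tfrac12\|w\|_z\ \text{ if }\langle\Ree z,w\rangle=0,\qquad e^{t}\|w\|_{a_tz}\geq2\|w\|_z\ \text{ if }\langle w,\Imm z\rangle=0 .
\]
\end{thm}

Define
\[
\cE(z,t)=\sup\{e^{-t}\|w\|_{a_tz}:\ w\text{ real},\ \|w\|_z\leq1,\ \langle\Ree z,w\rangle=0\}.
\]
This is continuous in $z$ and nonincreasing in $t$. By Theorem \ref{forni}, it tends to $0$ if $z$ is recurrent. It decays exponentially if the orbit spends a set of times of positive lower density in a compact set.

\begin{thm}[\cite{EM18,EMM15,Wri14}]\label{rigid}
Every ergodic probability measure invariant under all $a_t$ and $u_r$ is one of the measures $\nu_\cN$. There are countably many affine invariant submanifolds. Each is locally a finite union of linear sheets defined over $\overline{\mathbb Q}$. Every closed $G$-invariant set is a finite union of affine invariant submanifolds.
\end{thm}

\subsection{Nondivergence}
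By \cite[Theorem 6.3]{MW02}, there are $C,\alpha,\rho_0>0$ with the following property. If $\rho\leq\rho_0$ and each saddle connection has length at least $\rho$ somewhere on a horocycle arc, then $\sys<\epsilon$ on a proportion at most $C(\epsilon/\rho)^\alpha$ of the arc. For the arc $a_Lu_{[-2,2]}z$ we may take $\rho=\min\{\rho_0,e^L\sys(z)\}$. Hence $f_*=1+\sys^{-\alpha/2}$ satisfies
\begin{equation}\label{eq:sys}
\int_{-2}^2f_*(a_Lu_rz)\,dr\leq Ce^{-\alpha L/2}f_*(z)+C\qquad(L\geq0).
\end{equation}

\begin{thm}[{\cite[Proposition 2.13]{EMM15}}]\label{emm}
Let $\cN$ be a finite, possibly empty, union of proper affine invariant submanifolds. There is a function $f_\cN:\cH\to[1,\infty]$ with the following properties.
\begin{enumerate}[\ \ \ (a)]
\item It is infinite exactly on $\cN$. A subset of $\cH\setminus\cN$ is relatively compact in $\cH\setminus\cN$ if and only if $f_\cN$ is bounded on it.
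\item There is $B$ such that for every $c>0$ and all large $t$, the mean of $f_\cN$ on the circle $a_t\mathrm{SO}(2)z$ is at most $cf_\cN(z)+B$, for all $z$.
\item The ratio $f_\cN(gz)/f_\cN(z)$ is bounded when $g$ is bounded.
\end{enumerate}
\end{thm}
For a union, one adds the functions of its members. The next two statements are standard (compare \cite{Ath06,CE15}).

\begin{lem}\label{ld}
Let $f_k\geq1$ be adapted to a filtration $(\cF_k)$, with $f_0$ constant and $\E[f_{k+1}\mid\cF_k]\leq e^{-1}f_k+B$, where $B\geq1$. Let $0<\epsilon<1$. The probability that $f_k\geq40B/\epsilon$ for at least $\epsilon n$ indices $k<n$ is at most $2f_0e^{-\epsilon n/4}$.
\end{lem}
\begin{proof}
Put $R=4B/\epsilon$. Then $\E[f_{k+1}+R\mid\cF_k]$ is always at most $e^{\epsilon/4}(f_k+R)$, and it is at most $e^{-1/2}(f_k+R)$ when $f_k\geq10R$. Let $N_n$ count the indices $k<n$ with $f_k\geq10R$. Then $(f_n+R)e^{N_n/2-\epsilon n/4}$ is a supermartingale, and Markov's inequality applies.
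\end{proof}

\begin{cor}\label{ldhoro}
Given $\cN$ as above and $\epsilon>0$, there are a compact set $F\subset\cH\setminus\cN$ and $C,c>0$ with the following property. For all $z\notin\cN$ and $L>0$, the set of $r\in[-2,2]$ such that $a_tu_rz\notin F$ for more than a proportion $\epsilon$ of the times $t\in[0,L]$ has measure at most $Cf_\cN(z)e^{-cL}$.
\end{cor}
\begin{proof}
For bounded $r$, the element $a_tu_r$ is a bounded element times $a_t$ times the rotation by $-\arctan r$. So by (b) and (c) we can choose $m$, with $b=e^{2m}$ an integer, such that
\[
\frac1b\sum_{i=0}^{b-1}f_\cN(a_mu_{i/b}z)\leq e^{-1}f_\cN(z)+B'.
\]
Apply Lemma \ref{ld}, with $\epsilon/2$, to $f_k(r)=f_\cN(a_{km}u_{r_k}z)$ on each unit interval, where $r_k$ is $r$ truncated to $k$ digits in base $b$. Then use (a) and (c).
\end{proof}

\subsection{Triangulation}\label{sub:tri}
A triangulation of a surface by saddle connections persists on nearby surfaces. These are then described by closed forms on one triangulated surface, constant on each triangle and determined by their periods.

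\begin{defn}[Normalized curve]
A curve $x(s)$, defined on a compact interval $I$, is \emph{normalized} if:
\begin{itemize}
\item all $x(s)$ are described in this way on one triangulation, by forms $(dx_s,dy)$ whose area forms agree up to a factor $2$;
\item $\beta(s)=\Ree x(s)$ is $C^1$;
\item $\tau=\Imm x(s)$ is constant and has rationally independent coordinates.
\end{itemize}
\end{defn}
The last condition excludes horizontal saddle connections.

It suffices to prove both main theorems for normalized curves. Indeed, by the Lusin--Whitney theorem, outside a set of arbitrarily small measure $\beta$ and $\beta'$ agree with a $C^1$ curve and its derivative. Replace $\beta$ by this curve and work near a point $s_*$ of agreement. Choose $\tau$ near $\Imm x(s_*)$ with rationally independent coordinates, and put
\[
q(s)=\langle\beta(s),\tau\rangle,\qquad x^*(s)=(\beta(s)/q(s),\ \tau).
\]
This curve is normalized on a small interval, and $\langle\beta,\beta'\rangle$ is divided by $q^2$. At points of agreement, $x(s)$ and $x^*(s)$ have the same vertical foliation. Moreover $x(s)=a_{\log q(s)}x^*(s)+iw$ with $w$ small and $\langle\beta(s),w\rangle=0$. So if $x^*(s)$ is recurrent, the two geodesics are forward asymptotic after a shift of time.

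\section{Pieces of a translation surface}\label{sec:pieces}
We use an elementary version of the thick--thin decomposition (compare \cite{MS91,Raf07}). Let $D=D_z$ be the distance to $\Sigma$, and let $C_0$ be the sum of the cone angles. The set $\{D=\rho\}$ has length at most $C_0\rho$, and $\{D\leq\rho\}$ has area at most $C_0\rho^2$.

The points with several shortest paths to $\Sigma$ form the Voronoi graph. It has straight edges, and the numbers of its edges and vertices are bounded in terms of $(M,\Sigma)$ \cite[\S4]{MS91}. On each edge $D$ is strictly convex, and off the graph it is a radial coordinate. The values of $D$ at the vertices and its minima on the edges are the \emph{critical values}. Their number is at most some $n_0=n_0(M,\Sigma)$. Over an interval without critical values, the level sets of $D$ form a product family of piecewise smooth curves.

\begin{defn}[Gap, piece]
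A pair $(H,\ell)$ is a \emph{gap} of $z$ if $\ell\geq10C_0H>0$ and $[H,\ell]$ contains no critical value. A \emph{piece} for this gap is a component $Y$ of $\{D>H\}$. For $\rho\in[H,\ell]$ we put $Y_\rho=Y\cap\{D>\rho\}$. This set is nonempty, connected and isotopic to $Y$.
\end{defn}

Every sequence of surfaces has a subsequence with gaps $(H_n,\ell)$, where $H_n\to0$ and $\ell>0$ is fixed and as small as we like. To see this, make all the critical values converge in $[0,\infty]$.

\begin{lem}\label{piece}
Let $Y$ be a piece for the gap $(H,\ell)$.
\begin{enumerate}[\ \ \ (a)]
\item $Y$ is essential and its boundary has length at most $C_0H$. A closed curve with positive geometric intersection number with a boundary curve has length at least $\ell/2$.
\item If $Y$ is an annulus, every point of $Y_\ell$ lies on a closed geodesic of length at most $C_0H$, isotopic to the boundary curves.
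\item Let $\rho\in[2H,\ell]$. If an essential loop of length less than $\rho/4$ meets $Y_\rho$, then $Y$ is an annulus containing the loop.
\end{enumerate}
\end{lem}
\begin{proof}
Let $A\subset S$ be a compact disc or annulus that contains $Y$ and is bounded by boundary curves of $Y$. Let $p\in Y_\ell$. Choose a unit linear form that vanishes on the holonomy of the boundary curves. It has a primitive $\Phi$ on $A$, and $\Phi(\partial A)$ has measure at most $C_0H$. The immersed flat disc of radius $\ell-H$ about $p$ lies in $A$. So some level set of $\Phi$ passes within $C_0H$ of $p$ and misses $\partial A$. Its components are closed geodesics, which have nonzero holonomy. Hence $A$ is an annulus, and these geodesics are parallel to its boundary and have length at most $C_0H$. Translating one of them inside the immersed disc gives one through $p$. This proves (b).

If a boundary curve of $Y$ bounded a disc in $S$, the disc would contain $Y$, because the other side is joined to $\Sigma$ within $\{D<H\}$. We have just excluded this. A curve that crosses a boundary curve essentially must traverse a collar from $\{D=H\}$ to $\{D=\ell\}$. This proves (a).

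A loop as in (c) lies in $Y$. It lifts to a non-closed path in the immersed disc of radius $\rho$ about one of its points in $Y_\rho$. Straightening the path gives a closed geodesic of length less than $\rho/4$. On the boundary of the maximal cylinder containing this geodesic we have $D<\rho/4$. So the connected set $Y_{\rho/2}$ lies in the cylinder. Being essential, it is an annulus.
\end{proof}

The next lemma compares pieces at two different times.

\begin{lem}\label{compare}
Let $z'=a_Tz$ have a gap $(L,L')$. Let $U\subset S$ be an essential subsurface with $\chi(U)<0$ and $|\partial U|_{z'}<L'/4$. Suppose that, for some $\Lambda>|\partial U|_z$, every essential loop meeting $U$ has $z$-length at least $\Lambda$. If $Y'$ is a piece of $z'$ and $Y'_{L'}$ meets $U$, then either $Y'$ is isotopic to $U$, or some boundary curve of $Y'$ is isotopic to an interior curve of $U$.
\end{lem}
\begin{proof}
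Let $\Gamma$ be an embedded representative of $\partial U$, so close to the geodesic one that its length is less than $\Lambda$ on $z$ and less than $L'/4$ on $z'$. It bounds a subsurface $U^\flat$ isotopic to $U$. Since $\Gamma$ misses $U$, and $U$ cannot be isotoped off itself, we have $U\subset U^\flat$.

Let $p\in U\cap Y'_{L'}$. A closed geodesic isotopic to a component of $\Gamma$ has $z$-length less than $\Lambda$, so it does not pass through $p$. By Lemma \ref{piece}(b), $Y'$ is therefore not an annulus parallel to a component of $\Gamma$. By Lemma \ref{piece}(c), $\Gamma$ misses $Y'_{L'}$, and hence $Y'_{L'}\subset U^\flat$. Finally, an essential subsurface of $U^\flat$ whose boundary curves are all peripheral is either a peripheral annulus or isotopic to $U^\flat$.
\end{proof}

\section{Recurrence along curves}\label{sec:rec}
Let $x(s)$ be a normalized curve, and put $\eta_s=\frac{d}{ds}dx_s$. This closed form is continuous in $s$ and has periods $\beta'(s)$. Fix $C_1\geq1$ such that $|\eta_s|\leq C_1(|dx_{s'}|+|dy|)$ for all $s,s'\in I$.

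\begin{defn}[Drift]
Let $V_s$ be the unit vertical vector field of $x(s)$. The \emph{drift} $\kappa_s$ is the limit of the Birkhoff averages of $\eta_s(V_s)$ along the vertical flow. It is defined almost everywhere on $M$, and $|\kappa_s|\leq C_1$.
\end{defn}

If $A\subset M$ is measurable and invariant under the vertical flow, then $1_A\,dx_s$ is a closed form and
\begin{equation}\label{eq:drift}
\int_A\kappa_s\,dx_s\wedge dy=\int_Adx_s\wedge\eta_s=\langle[1_A\,dx_s],\beta'(s)\rangle .
\end{equation}
In particular, $\kappa_s\neq0$ in $L^1$ if $\langle\beta(s),\beta'(s)\rangle\neq0$.

\begin{thm}\label{rec}
For almost every $s$ such that $x(s)$ has no vertical saddle connection and $\kappa_s\neq0$ in $L^1$, the surface $x(s)$ is recurrent.
\end{thm}

Let $\mathsf m$ be the area measure of one fixed surface on the curve. The \emph{weight} of $A\subset M$ is $\mathsf w_s(A)=\int_A|\kappa_s|\,d\mathsf m$.

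\begin{defn}[Moving sequence]
A \emph{$(k,\ell,c)$-sequence} for $s$, where $\ell,c>0$, consists of times $t_n\to\infty$, gaps $(H_n,\ell)$ of $a_{t_n}x(s)$ with $H_n\to0$, and pieces $Y^n$ for these gaps such that
\[
\chi(Y^n)<0,\qquad\xi(Y^n)=k,\qquad\mathsf w_s(Y^n_\ell)\geq c .
\]
\end{defn}

\subsection{Preparation}
\begin{lem}\label{initial}
If $x(s)$ has no vertical saddle connection and $\kappa_s\neq0$, then $s$ has a $(k,\ell,c)$-sequence for some $k,\ell,c$.
\end{lem}
\begin{proof}
We use towers, as in \cite{Kat80}. The first return map to a horizontal segment of length $1/n$ cuts $M$, up to a null set, into a bounded number of embedded open rectangles. One of them has weight at least some $c_1>0$ independent of $n$, so its area is bounded below. Choose $t_n$ so that it is a square on $a_{t_n}x(s)$. Then $t_n\to\infty$, and the side of the square is bounded below.

Pass to a subsequence with gaps $(H_n,\ell)$, with $\ell$ small. The points of the square at distance more than $\ell$ from its boundary have weight at least $c_1/2$ and lie in a single $Y^n_\ell$. By Lemma \ref{piece}(b), applied at the centre, $Y^n$ is not an annulus for large $n$. A further subsequence makes $\xi(Y^n)$ constant.
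\end{proof}

Next we show that the curve shears each moving piece at a nearly constant rate. That ergodic components separate into the parts of a degenerating surface is an idea from \cite{Mas92,McM13}.

\begin{lem}\label{speed}
Take a $(k,\ell,c)$-sequence for $s$. Put $z^n=a_{t_n}x(s)$, $\eta^n=e^{-t_n}\eta_s$ and $dy^n=e^{-t_n}dy$. There are real numbers $\kappa^n$ with $\liminf|\kappa^n|\geq c$, and $\epsilon_n\to0$, with the following property. If $\gamma$ is an interior curve of $Y^n$, with geodesic representative $\sigma_1\cdots\sigma_q$ on $z^n$, then
\[
\sum_{i}\Big|\int_{\sigma_i}(\eta^n-\kappa^ndy^n)\Big|\leq\epsilon_n|\gamma|_{z^n}.
\]
\end{lem}
\begin{proof}
We work on $z^n$ and write $Y=Y^n$. The form $\eta^n$ is uniformly bounded, and its horizontal component is $O(e^{-2t_n})$. Fix $\rho\in(0,\ell/2)$ and put $\delta=\rho/200$. Here $o(1)$ refers to $n\to\infty$ with $\rho$ fixed.

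\emph{The form inside the piece.} By the ergodic theorem, outside a set of area $o(1)$ every point $p$ has the following property: for all $|y|\leq1$, the integral of $\eta^n$ along the vertical segment of signed length $y$ from $p$ is $\kappa_s(p)y+o(1)$, uniformly. Call these points typical.

By Lemma \ref{piece}(c), for large $n$ each point of $\overline{Y_\rho}$ is the centre of an embedded flat disc of radius $10\delta$. Choose a typical point $p$ within $\delta$ of the centre. Since the horizontal component of $\eta^n$ is $o(1)$, a primitive of $\eta^n-\kappa_s(p)dy^n$ has oscillation $o(1)$ on the concentric disc of radius $5\delta$. The connected set $\overline{Y_\rho}$ is covered by $O(\delta^{-2})$ discs of radius $\delta$, and the constants $\kappa_s(p)$ of two intersecting discs differ by $o(1)$.

So there is $\kappa^n$ such that $\kappa_s=\kappa^n+o(1)$ at all typical points of $Y_\rho$. We can take $\kappa^n$ independent of $\rho$, since $Y_\ell\subset Y_\rho$. The bound $\mathsf w_s(Y_\ell)\geq c$ gives $\liminf|\kappa^n|\geq c$. Also
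\begin{equation}\label{eq:segment}
\int_\sigma(\eta^n-\kappa^ndy^n)=o(1)
\end{equation}
uniformly over the segments $\sigma$ of length at most $2\delta$ that meet $\overline{Y_\rho}$.

\emph{The geodesic lies mostly inside the piece.} Let $\gamma'$ be an embedded representative of $\gamma$ of length at most $(1+\epsilon)|\gamma|$, with $\epsilon<1$. Lift it to a simple closed curve in the cover of $S$ associated with $\pi_1(Y)$. In this cover $Y$ lifts homeomorphically, and the complement of the lift of $Y_{\rho'}$ is a union of half-open annuli.

Let $N(\rho')$ be the number of points in which the lifted curve meets the boundary of the lift of $Y_{\rho'}$. Since $D$ is $1$-Lipschitz, $\int_\rho^\ell N(\rho')\,d\rho'\leq2|\gamma|$. Hence some $\rho'\in[\rho,\ell]$ satisfies
\[
\rho'N(\rho')\leq2|\gamma|/\log(\ell/\rho).
\]
The lifted curve meets the lift of $Y_{\rho'}$, because $\gamma$ is interior. Each of its at most $N(\rho')$ arcs outside this lift is a simple arc in a half-open annulus with ends on the boundary. It is thus homotopic to a boundary arc of length at most $C_0\rho'$. Replacing all these arcs cannot produce a curve shorter than $|\gamma|$. So their total length is at most $\epsilon|\gamma|+C_0\rho'N(\rho')$. Letting $\gamma'$ tend to the geodesic, we find that the geodesic has length at most $2C_0|\gamma|/\log(\ell/\rho)$ outside $\overline{Y_\rho}$.

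\emph{Conclusion.} Cut each $\sigma_i$ that meets $\overline{Y_\rho}$ into segments with lengths in $[\delta,2\delta]$. Use \eqref{eq:segment} for the segments that meet $\overline{Y_\rho}$, and the boundedness of the forms everywhere else. The sum in the lemma is then at most $\big(o(1)+O(1/\log(\ell/\rho))\big)|\gamma|$. As $\rho$ is arbitrary, the lemma follows.
\end{proof}

Saddle connections do not persist as $s$ varies. The following lemma is our substitute for persistence.

\begin{lem}\label{turn}
Let $z=(dx,dy)$ and $z'=(dx',dy)$ be two structures on one triangulation, with no horizontal saddle connections. Let $\sigma_1\cdots\sigma_q$ be the $z$-geodesic representative of $\gamma$, and let $e_i$ be the sign of $\int_{\sigma_i}dy$. Then
\[
\Big|\sum_ie_i\int_{\sigma_i}dx'\Big|\leq h_{z'}(\gamma).
\]
\end{lem}
\begin{proof}
If all the signs agree, the left side is $|\int_\gamma dx'|$ and there is nothing to prove. Otherwise lift the geodesic to the completed universal cover of $S$. Let $P_j$, $j\in\mathbb Z$, be the successive vertices at which the sign changes.

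The two segments at $P_j$ both point down from $P_j$, or both point up, and the angle between them is at least $\pi$. So this angle contains two consecutive horizontal rays $R_1,R_2$ from $P_j$. Each ray is infinite and separates the cover, with $P_{j-1}$ and $P_{j+1}$ on opposite sides. The $z'$-geodesic from $P_{j-1}$ to $P_{j+1}$ therefore meets both closed rays. But $R_1\cup R_2$ is a horizontal geodesic for $z'$ too, and is thus convex. Hence this $z'$-geodesic passes through $P_j$.

It follows that the $z'$-segments $[P_j,P_{j+1}]$ concatenate to a lift of the $z'$-geodesic representative of $\gamma$. Summing over one period gives $h_{z'}(\gamma)\geq\sum_j|\int_{P_j}^{P_{j+1}}dx'|$. Since the signs are constant between $P_j$ and $P_{j+1}$, this proves the lemma.
\end{proof}

\subsection{Improving the complexity}
\begin{proof}[Proof of Theorem \ref{rec}]
Let $E$ be the set of $s$ that satisfy the hypotheses and for which $x(s)$ is divergent. Suppose that $E$ has positive outer measure. For $s\in E$, let $k(s)$ be the largest $k$ for which $s$ has a $(k,\ell,c)$-sequence with some $\ell,c$. It exists by Lemma \ref{initial}.

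The numbers $\ell$ and $c$ may be taken rational, and $L^1(\mathsf m)$ is separable. So there are $k,\ell,c$ and a set $E'\subset E$ of positive outer measure such that, for all $s,s'\in E'$,
\begin{equation}\label{eq:Eprime}
k(s)=k,\qquad s\text{ has a }(k,\ell,c)\text{-sequence},\qquad\|\kappa_s-\kappa_{s'}\|_{L^1(\mathsf m)}\leq c/4 .
\end{equation}

\emph{Step 1: choice of scales.} Put $\theta=1/(16C_1)$ and
\[
K=20C_0+\fr{}{}24(2n_0+1)n_1C_0/(c\theta).
\]
Let $L_j=K^jL_0$ for $0\leq j\leq2n_0+1$. Choose $L_0$ so small that $2C_1C_0L_j^2\leq c/4$ for all these $j$. Then on any $a_tx(s)$ the sets $\{D\leq L_j\}$ have weight at most $c/4$. Every surface has a gap among the $2n_0+1$ pairs $(L_j,L_{j+1})$.

Say that $a_tx(s)$ is \emph{opened} if one of these pairs is a gap with a piece $Y'$ satisfying
\[
\chi(Y')<0,\qquad\xi(Y')=k,\qquad\mathsf w_s(Y')\geq c/2,\qquad|\partial Y'|\geq L_0/3 .
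\]
For $s\in E'$ this cannot happen at arbitrarily large times. Otherwise, pass to a subsequence of these times with gaps $(H_n,\ell')$, where $H_n\to0$ and $\ell'<L_0$. Let $Y''$ be the piece for the new gap that contains $Y'$, so that $Y'\subset Y''_{\ell'}$. The boundary curves of $Y''$ have lengths tending to $0$. So some boundary curve of $Y'$ is interior in $Y''$, and $\xi(Y'')>k$. This contradicts $k(s)=k$.

Shrinking $E'$, we may assume that there is $t_*$ such that $a_tx(s)$ is not opened for any $s\in E'$ and $t\geq t_*$. Let $s_0\in E'$ be an interior point of $I$ at which $E'$ has outer density $1$.

\emph{Step 2: rescaling.} Take a $(k,\ell,c)$-sequence for $s_0$, and write $t,H,Y$ for $t_n,H_n,Y^n$, with $n$ large. Let $r_0=1/(100C_1)$. For $|r|\leq2r_0$ put
\[
s(r)=s_0+e^{-2t}r,\qquad z_r=a_tx(s(r)).
\]
The forms of $z_r$ are $dX_r=e^tdx_{s(r)}$ and $dY=e^{-t}dy$, and $\partial_rdX_r=e^{-t}\eta_{s(r)}$. Hence
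\[
|dX_{r'}-dX_r|\leq C_1|r'-r|\,(|dX_r|+|dY|).
\]
So the metrics $z_r$ agree up to a factor $2$. Write $h_r=h_{z_r}$, and $v=v_{z_r}$, which does not depend on $r$. Evaluating on geodesic representatives gives, for every class $\gamma$,
\begin{equation}\label{eq:lip}
|h_{r'}(\gamma)-h_r(\gamma)|\leq C_1|r'-r|\,(h_r(\gamma)+v(\gamma)).
\end{equation}

Since $x(s_0)$ is divergent, some boundary curve of $Y$ is not a puncture loop. Indeed, otherwise $M\setminus Y_\ell$ would be a union of discs, each containing one point of $\Sigma$, and $z_0$ would have no saddle connection shorter than $\ell$.

Let $R$ be the set of $r\in[-r_0,r_0]$ with $s(r)\in E'$. We shall show that $R$ has outer measure at most $r_0$ for all large $n$, which contradicts the choice of $s_0$.

For $r\in R$ there is no vertical saddle connection, so $0<h_r(\partial Y)\leq2C_0H$. Also $v(\partial Y)\leq C_0H$. Define the integer $T=T(r)$ by
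\begin{equation}\label{eq:T}
L_0/e<e^Th_r(\partial Y)\leq L_0 .
\end{equation}
Then $T(r)\to\infty$ uniformly as $n\to\infty$. On $z'=a_Tz_r$ we have $L_0/3\leq|\partial Y|_{z'}\leq2L_0$.

\emph{Step 3: a short curve inside $Y$.} Let $r\in R$, and let $(L_j,L_{j+1})$ be a gap of $z'$. By Lemma \ref{piece}(c), essential loops meeting $Y_\ell$ have $z_r$-length at least $\ell/8$. So Lemma \ref{compare} applies to $z=z_r$ and $U=Y_\ell$. By \eqref{eq:Eprime} and the choice of $L_0$,
\[
\mathsf w_{s(r)}\big(Y_\ell\cap\{D_{z'}>L_{j+1}\}\big)\geq c/2 .
\]
At most one piece of $z'$ is isotopic to $Y$. If it contained this whole set, $z'$ would be opened. So some other piece meets the set, and Lemmas \ref{compare} and \ref{piece}(a) give an interior curve $\gamma$ of $Y$ such that
\begin{equation}\label{eq:witness}
|\gamma|_{a_Tz_r}\leq C_0L_j,\qquad|\gamma'|_{a_Tz_r}\geq L_{j+1}/2\ \text{ whenever }i(\gamma,\gamma')>0 .
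\end{equation}
Here $i$ is the geometric intersection number. Call the triple $(\gamma,T,j)$ a \emph{witness} for $r$.

Every representative of $\gamma$ meets $Y_\ell$, so $|\gamma|_{z_0}\geq\ell/4$. Since $h_r(\gamma)\leq C_0L_je^{-T}$ is much smaller than $\ell$, we obtain
\begin{equation}\label{eq:vert}
h_r(\gamma)\leq v(\gamma),\qquad v(\gamma)\geq|\gamma|_{z_0}/4\geq\ell/16 .
\end{equation}

\emph{Step 4: one witness.} Let $\sigma_1\cdots\sigma_q$ be the $z_0$-geodesic representative of $\gamma$, with signs $e_i$ as in Lemma \ref{turn}. Put $\Phi(r)=\sum_ie_i\int_{\sigma_i}dX_r$. By Lemma \ref{speed} and the continuity of $\eta_s$ in $s$,
\[
\Phi'(r)=\kappa^nv(\gamma)+o(1)|\gamma|_{z_0},
\]
uniformly in $r$ and $\gamma$. By \eqref{eq:vert}, $|\Phi'|\geq cv(\gamma)/2$ for large $n$. Lemma \ref{turn} gives $|\Phi(r)|\leq h_r(\gamma)$. So the parameters with witness $(\gamma,T,j)$ lie in an interval of length
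\begin{equation}\label{eq:short}
4C_0L_je^{-T}/(cv(\gamma)).
\end{equation}

\emph{Step 5: all witnesses.} We adapt the bounded multiplicity argument of \cite{KMS86,MW02}. For each witness $\omega=(\gamma,T,j)$, choose a parameter $r_\omega\in R$ that it witnesses. Let $J_\omega$ be the interval with centre $r_\omega$ and radius $\theta L_{j+1}e^{-T}/v(\gamma)$. By \eqref{eq:vert}, it lies in $[-2r_0,2r_0]$ for large $n$.

Suppose that $J_\omega$ meets $J_{\omega'}$, where $\omega'=(\gamma',T,j)$ and $v(\gamma')\leq v(\gamma)$. Then $|r_\omega-r_{\omega'}|\leq2\theta L_{j+1}e^{-T}/v(\gamma')$. By \eqref{eq:lip}, \eqref{eq:witness} and \eqref{eq:vert}, the length of $\gamma'$ on $a_Tz_{r_\omega}$ is at most
\[
2C_0L_j+4C_1\theta L_{j+1}<L_{j+1}/2 .
\]
So $i(\gamma,\gamma')=0$. Hence, for fixed $T$ and $j$, a point lies in at most $n_1$ of the intervals.

Next, if $r\in J_\omega$, then \eqref{eq:lip} and \eqref{eq:vert} give
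\[
e^T|h_r(\partial Y)-h_{r_\omega}(\partial Y)|\leq C_1\cdot\frac{16\theta L_{j+1}}{\ell}\cdot3C_0H\leq\frac{L_0}{10}
\]
for large $n$. By \eqref{eq:T}, $e^Th_r(\partial Y)\in[L_0/5,2L_0]$. So a given $r$ allows at most three values of $T$. Altogether,
\[
\sum_\omega|J_\omega|\leq(2n_0+1)\cdot3n_1\cdot4r_0 .
\]
The length \eqref{eq:short} equals $2C_0|J_\omega|/(c\theta K)$. Therefore $R$ has outer measure at most $24(2n_0+1)n_1C_0r_0/(c\theta K)\leq r_0$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Pass to the suspensions and normalize the curve as in \S\ref{sub:tri}. If alternatives (2) and (3) fail at $s$, then there is no vertical saddle connection, and $\kappa_s\neq0$ by \eqref{eq:drift}. For almost every such $s$, Theorem \ref{rec} gives recurrence, and hence unique ergodicity. \qed

\begin{proof}[Proof of Corollary \ref{cor2}]
Almost every $\lambda(s)$ has rationally independent coordinates. By Theorem \ref{main1} and analyticity, we may assume that $Q(\lambda,\lambda')\equiv0$, and so $Q(\lambda,\lambda'')\equiv0$. If $Q$ had rank $2$, the image of the curve in $\R^4/\ker Q$ would lie in a line, contrary to the hypothesis. So $Q$ is nondegenerate. The vectors $\lambda,\lambda',\lambda''$ are independent for almost every $s$, and cannot span an isotropic subspace. Hence $Q(\lambda',\lambda'')\neq0$ almost everywhere.

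Suppose $\cT_\lambda$ has no connection. Its invariant measures are determined by their length vectors, these vectors are pairwise $Q$-orthogonal, and each defines an exchange topologically conjugate to $\cT_\lambda$ \cite{Kat73,Yoc10}. So if $\cT_{\lambda(s)}$ is not ergodic, an invariant set and its complement give $\lambda(s)=\mu_1+\mu_2$, where $\mu_1,\mu_2$ span a Lagrangian plane.

For almost every such $s$, Theorem \ref{rec} forces $\kappa_s=0$. Then $Q(\mu_i,\lambda'(s))=0$ by \eqref{eq:drift}, so $\lambda'(s)$ lies in this plane. Thus for all small $r$, the vector $\lambda_r(s)=\lambda(s)+r\lambda'(s)$ is a positive combination of $\mu_1$ and $\mu_2$. It defines an exchange that has no connection and is not uniquely ergodic. For each rational $r\neq0$ this happens only on a null set of $s$, by Theorem \ref{main1}, because $Q(\lambda_r,\lambda_r')=r^2Q(\lambda',\lambda'')$.
\end{proof}

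\section{Margulis functions}\label{sec:marg}
In this section $x(s)$ is a normalized curve in $\cH$. The condition $\langle\beta,\beta'\rangle\neq0$ is open. After a $C^1$ change of parameter, and on a small interval, we may therefore assume that
\[
\langle\beta(s),\beta'(s)\rangle=1,\qquad\tfrac12\leq\langle\beta(s),\beta'(s')\rangle\leq2\qquad(s,s'\in I).
\]
Let $I_{\rm rec}$ be the set of $s$ for which $x(s)$ is recurrent, and write $\cE(s,t)=\cE(x(s),t)$. By Theorem \ref{rec}, it suffices to treat almost every $s\in I_{\rm rec}$.

\subsection{Drift towards the horocycle}
Put $\rho_{s,t}(s')=e^{2t}\langle\beta(s),\beta(s')\rangle$. Its derivative in $s'$ lies in $[e^{2t}/2,2e^{2t}]$.

\begin{lem}\label{shadow}
There is $C_2$ with the following property. If $t,L\geq0$, $|s'-s|\leq e^{-2t}$ and $C_2e^{2L}\cE(s,t)\leq1$, then $\rho=\rho_{s,t}(s')$ lies in $[-2,2]$ and
\[
\dist\big(a_{t+L}x(s'),\ a_Lu_\rho a_tx(s)\big)\leq C_2e^{2L}\cE(s,t).
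\]
\end{lem}
\begin{proof}
Let $w=\beta(s')-\beta(s)-e^{-2t}\rho\,\tau$. Since all areas equal $1$, we have $\langle\beta(s),w\rangle=\langle w,\tau\rangle=0$. Also $\|w\|_{x(s)}=O(e^{-2t})$, so $\|e^tw\|_{a_tx(s)}=O(\cE(s,t))$. Now
\[
a_{t+L}x(s')=a_Lu_\rho a_tx(s)+e^{t+L}w,
\]
and $a_Lu_\rho$ distorts norms by $O(e^{2L})$.
\end{proof}

\begin{prop}\label{tight}
For almost every $s\in I_{\rm rec}$, the time averages along $a_tx(s)$ are tight, and $\cE(s,t)$ decays exponentially.
\end{prop}
\begin{proof}
Let $m$ be a large constant with $b=e^{2m}$ an integer. Let $s_0\in I_{\rm rec}$ be interior to $I$. Since $\cE(s,t)$ is continuous in $s$ and monotone in $t$, there are $t_0$ and an interval $J$ about $s_0$ of length $e^{-2t_0}$ such that $C_2e^{2m}\cE(s,t)\leq1$ for $s\in J$ and $t\geq t_0$.

Let $\cF_k$ be the partition of $J$ into $b^k$ equal intervals. On each of them, let $f_k$ be the supremum of $f_*(a_{t_0+km}x(s))$. By Lemma \ref{shadow} with $L=0$, the supremum and the infimum agree up to a factor independent of $m$. By Lemma \ref{shadow} with $L=m$ and \eqref{eq:sys},
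\[
\E[f_{k+1}\mid\cF_k]\leq Ce^{-\alpha m/2}f_k+C,
\]
with $C$ independent of $m$. Fix $m$ so that Lemma \ref{ld} applies. The Borel--Cantelli lemma gives tightness for almost every $s\in J$, and then Theorem \ref{forni} gives the decay. Countably many such $J$ cover the interior points of $I$ in $I_{\rm rec}$.
\end{proof}

\subsection{Additional invariance}
The following martingale argument is modelled on \cite{CE15}.

\begin{prop}\label{inv}
For almost every $s\in I_{\rm rec}$, every limit of the time averages along $a_tx(s)$ is invariant under all $u_r$.
\end{prop}
\begin{proof}
By separability, it suffices to show that the time averages of $\psi=\phi\circ u_r-\phi$ tend to $0$ for almost every $s\in I_{\rm rec}$, where $r$ and the compactly supported Lipschitz function $\phi$ are fixed. Let $b=e^{2m}$ be an integer and let $\cF_k$ be the $b$-adic partition of level $k$. We may work within one $b$-adic interval contained in $I$. Put
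\[
X_k(s)=\int_{km}^{(k+1)m}\psi(a_tx(s))\,dt .
\]
The implied constants below do not depend on $m$.

Since $\dist(a_tx(s),a_tx(s'))=O(e^{2t}|s-s'|)$, we have $X_k=\E[X_k\mid\cF_{k+1}]+O(1)$. Now fix $s\in I_{\rm rec}$ and let $k\to\infty$. On the atom of $\cF_k$ containing $s$, the derivative of $\rho_{s,km}$ is $(1+o(1))b^k$. So by Lemma \ref{shadow} there is an interval $J_k$ of length $1$ with
\[
\E[X_k\mid\cF_k](s)=\int_0^m\int_{J_k}\psi(a_Lu_\rho a_{km}x(s))\,d\rho\,dL+o(1).
\]
As $u_ra_Lu_\rho=a_Lu_{\rho+re^{-2L}}$, the inner integral is $O(e^{-2L})$. Hence $\E[X_k\mid\cF_k](s)=O(1)$ for large $k$.

The averages of the bounded martingale differences $\E[X_k\mid\cF_{k+1}]-\E[X_k\mid\cF_k]$ tend to $0$ almost everywhere. So the time averages of $\psi$ are eventually $O(1/m)$. Now let $m\to\infty$.
\end{proof}

\subsection{Isolation}
Fix a proper affine invariant submanifold $\cN$ and write $f=f_\cN$.

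\begin{prop}\label{dich}
For almost every $s\in I_{\rm rec}$, at least one of the following holds:
\begin{enumerate}[\ \ \ (1)]
\item every limit of the time averages along $a_tx(s)$ gives zero mass to $\cN$;
\item there is $\zeta>0$ such that $f(a_tx(s))\geq e^{\zeta t}$ for all large $t$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix rational numbers $\epsilon\in(0,1/4)$ and $\vartheta>0$. Take $F$ and $c$ from Corollary \ref{ldhoro}, and let $F'\subset\cH\setminus\cN$ be a compact neighbourhood of $F$. Call an integer $t$ \emph{admissible} for $s$ if
\[
\cE(s,t)\leq e^{-\vartheta t},\qquad f(a_tx(s))\leq e^{c\vartheta t/6}.
\]
Call it \emph{successful} if the orbit of $x(s)$ lies in $F'$ for a proportion at least $1-\epsilon$ of the window $[t,t+\vartheta t/3]$.

For large $t$, cut $I$ into equal intervals of length between $e^{-2t}/2$ and $e^{-2t}$. Suppose one of them contains an $s$ for which $t$ is admissible. On this interval, Lemma \ref{shadow} holds throughout the window with error $O(e^{-\vartheta t/3})$. By Corollary \ref{ldhoro}, $t$ is successful outside a proportion $O(e^{-c\vartheta t/6})$ of the interval. By the Borel--Cantelli lemma, for almost every $s$ and for all choices of $\epsilon$ and $\vartheta$, every large admissible time is successful.

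Take such an $s$ that also satisfies Proposition \ref{tight}, and choose $\vartheta$ so that $\cE(s,t)\leq e^{-\vartheta t}$ for all large $t$. If (2) fails, then for every $\epsilon$ there are arbitrarily large admissible times, by Theorem \ref{emm}(c). The window of a large successful time has a visit to $F'$ in its last quarter, and hence an admissible time in its second half. So we obtain a sequence of successful times, each in the second half of the window of its predecessor. The times spent outside $F'$ therefore have upper density at most $2\epsilon$. As $\epsilon$ is arbitrary, (1) holds.
\end{proof}

To interpret alternative (2), we bound $f$ in terms of the distance to $\cN$. The proof expands a transversal displacement in steps of bounded length, as in \cite{Tan25}.

The preimage of $\cN$ in the Teichm\"uller space of the stratum is a locally finite union of sheets. In period coordinates each sheet is given by $W\otimes\mathbb C$, for a proper subspace $W\subset H^1(M,\Sigma;\R)$. Let $\cN'\subsetneq\cN$ be the image of the set of points lying on more than one sheet. It is closed and $G$-invariant, so Corollary \ref{ldhoro} applies to it.

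\begin{lem}\label{drift}
There are $A>0$ and a relatively compact open set $\mathcal U\subset\cH$, which meets $\cN$ and whose closure misses $\cN'$, such that $f(z)\leq A\dist(z,\cN)^{-A}$ on $\mathcal U$.
\end{lem}
\begin{proof}
Apply Corollary \ref{ldhoro} to $\cN'$ with $\epsilon=1/2$, and let $K_1=F\cap\cN$. For every $y\in\cN\setminus\cN'$ and almost every $r\in[-2,2]$, the geodesic $a_tu_ry$ spends infinite time in $K_1$. Choose compact sets $K_2,K$ in $\cN\setminus\cN'$ such that, within $\cN$, the set $K_2$ is a neighbourhood of $K_1$ and $K$ is a neighbourhood of $K_2$.

Let $y\in K$, and let $\bar w$ be a nonzero vector in the normal space $H^1(M,\Sigma;\mathbb C)/(W\otimes\mathbb C)$, equipped with the quotient norm. Choose $r$ as above such that the real part of $u_r\bar w$ is a nonzero class $p+W$. Put $y'=u_ry$. We claim that the norm of $e^t(p+W)$ at $a_ty'$ tends to infinity along the visits to $K_1$.

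If not, there are $p_t\in p+W$ with $e^t\|p_t\|_{a_ty'}$ bounded along a sequence of visits. Subtracting a multiple of $\Ree y'\in W$, we may assume that $\langle p_t,\Imm y'\rangle=0$. This changes the norm by a bounded factor, since $K_1$ is compact. Then $\|p_t\|_{y'}\to0$ by Theorem \ref{forni}. So $p\in W$, a contradiction.

The unit normal bundle over $K$ is compact. So for every $\Lambda$ there is a finite set $\mathcal G\subset G$ such that each pair $(y,\bar w)$ has some $g\in\mathcal G$ with $gy\in K_2$ and $\|g\bar w\|\geq\Lambda\|\bar w\|$. For $y\in K$ and small $w$, the distance from $y+w$ to $\cN$ is comparable to $\|\bar w\|$. Fix $\Lambda$ large, and then $\delta_0$ small. If $0<\dist(z,\cN)=\dist(z,K)\leq\delta_0$, then some $g\in\mathcal G$ satisfies
\[
2\dist(z,\cN)\leq\dist(gz,\cN)=\dist(gz,K)\leq C\dist(z,\cN).
\]
Start from $z\notin\cN$ near $K_1$. After $O(\log(1/\dist(z,\cN)))$ such steps we reach a fixed compact set disjoint from $\cN$, on which $f$ is bounded. Each step changes $f$ by a bounded factor. So a small neighbourhood of $K_1$ will do for $\mathcal U$.
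\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Take $s\in I_{\rm rec}$ that satisfies Propositions \ref{tight} and \ref{inv}, and Proposition \ref{dich} for each of the countably many $\cN$. Write $z_t=a_tx(s)$. By Theorem \ref{rigid}, every limit of the time averages is a countable convex combination of the measures $\nu_\cN$.

Suppose that $\nu_\cN$ occurs in one of these limits. Then the $\omega$-limit set of $z_t$ contains $\cN$. If $\cN$ is proper, alternative (2) of Proposition \ref{dich} holds, so the $\omega$-limit set is also contained in $\cN$. In either case it equals $\cN$. Hence only one $\cN$ can occur, which proves (1).

If $\cN=\cH$, then (2) and (3) are trivial. Suppose that $\cN$ is proper, and take $\mathcal U$ from Lemma \ref{drift}. Since $\nu_\cN(\mathcal U)>0$, genericity gives times $t_i\to\infty$ with $z_{t_i}\in\mathcal U$ and $t_{i+1}/t_i\to1$. By Proposition \ref{dich}(2) and Lemma \ref{drift}, there are $\zeta'>0$ and $y_i\in\cN$ with
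\[
\dist(z_{t_i},y_i)\leq e^{-\zeta't_i}\qquad\text{for all large }i .
\]
Lift the orbit to Teichm\"uller space. For large $i$, exactly one sheet passes near $z_{t_i}$. Let $W_i$ be its subspace. The point $a_{t_{i+1}-t_i}y_i$ lies on a sheet with the same subspace $W_i$. Its distance to $z_{t_{i+1}}$ is at most $e^{2(t_{i+1}-t_i)-\zeta't_i}$, which tends to $0$. So $W_i$ equals a fixed $W$ for all large $i$.

Comparing real parts gives $p_i\in W$ with $e^{t_i}\|\beta(s)-p_i\|_{z_{t_i}}\to0$. Since $e^t\|w\|_{z_t}$ is nondecreasing, $\|\beta(s)-p_i\|_{z_0}\to0$. Hence $\beta(s)\in W$. As $W$ is a proper subspace defined over $\overline{\mathbb Q}$, this proves (3).

Finally, fix a large $i$. Let $y'$ be the surface whose real part is $\Ree z_{t_i}$ and whose imaginary part is the multiple of $\Imm y_i$ that gives area one. Both parts lie in $W$ and $y'$ is close to $y_i$, so $y'\in\cN$. Moreover $y'-z_{t_i}$ is a small, purely imaginary vector whose pairing with $\Ree z_{t_i}$ vanishes. Therefore
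\[
\dist(a_ty',a_tz_{t_i})=O(\cE(z_{t_i},t))\to0,
\]
and (2) holds with $y=a_{-t_i}y'$. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
A hyperplane that does not contain $N$ meets it in a null set. So almost every $\lambda\in N$ has coordinates independent over $\mathbb Q$ in case (1), and over $\overline{\mathbb Q}$ in case (2). In an analytic chart, $Q(\lambda,\partial_i\lambda)\neq0$ almost everywhere, for some $i$. Apply Theorem \ref{main1} or Theorem \ref{main2} on the coordinate lines in direction $i$. Unique ergodicity and genericity are Borel conditions, so Fubini's theorem completes the proof.
\end{proof}

\end{document}
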